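\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\CH}{\mathcal{CH}}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Linear strong cosmic censorship on Kerr--de Sitter]{Linear Strong Cosmic Censorship on Kerr--de Sitter Spacetimes in the Full Subextremal Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every rotating subextremal Kerr--de Sitter spacetime, the solution of the wave equation with generic smooth initial data fails to be in $H^1_{\mathrm{loc}}$ at the Cauchy horizon. The same holds for the Klein--Gordon equation with any mass and, in every gauge, for the linearized Einstein equations. The singular solutions are quasinormal modes of the corotating photon orbit. We construct them by straightening the unstable manifold of this orbit and commuting the equation with its defining function.
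\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
A rotating subextremal Kerr--de Sitter black hole contains a Cauchy horizon. The metric extends smoothly across it, but the extension is not determined by the initial data. The strong cosmic censorship conjecture says that this situation is unstable. In Christodoulou's formulation \cite{Chr}, a generic perturbation should have no extension with locally square integrable Christoffel symbols. The linear version asks whether solutions of the wave equation, or of the linearized Einstein equations, with generic smooth data fail to be in $H^1_{\mathrm{loc}}$ at the Cauchy horizon.

With a positive cosmological constant, the answer depends on two competing exponential rates. A wave which decays like $e^{-\delta t}$ outside the black hole is expected to have $\frac12+\delta/\kappa_C$ derivatives in $L^2$ at the Cauchy horizon, where $\kappa_C$ is the surface gravity of that horizon. Since $\kappa_C\to0$ at extremality, the conjecture might fail for nearly extremal black holes \cite{Daf}, and for charged ones numerical work indicates that it does \cite{CCDHJ,Sar}. Dias, Eperon, Reall and Santos \cite{DERS} predicted, from geometric optics and numerical computation, that it never fails for Kerr--de Sitter. This paper proves their prediction for the linear equations.

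Our tool comes from Jia's work \cite{Jia} on normally hyperbolic trapping. There the equation is conjugated so that the unstable manifold becomes a coordinate hyperplane in phase space, and regularity is measured relative to that hyperplane. As in \cite{Dy16,Hin}, commuting with the quantized defining function of the unstable manifold improves the subprincipal term by the expansion rate. In \cite{Jia} this gives upper bounds on waves. We use it to produce waves that decay slowly.

\subsection{The main result}\label{sec:main}
Let $\Lambda,\mm,a>0$. (The sign of $a$ is a choice of axis.) Set $\alpha=\Lambda a^2/3$, $\Xi=1+\alpha$, and
\[
\Delta(r)=(r^2+a^2)\Big(1-\frac{\Lambda r^2}{3}\Big)-2\mm r,\qquad Y(x)=(1-x^2)(1+\alpha x^2).
\]
We assume that the parameters are \emph{subextremal}, meaning that $\Delta$ has four distinct real roots. By Descartes' rule of signs they are
\[
r_-<0<r_C<r_e<r_c,\qquad r_-=-(r_C+r_e+r_c).
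\]
We use coordinates $(x,\varphi)$ on $\mathbb S^2$, where $x$ is the cosine of the polar angle. With $\rho^2=r^2+a^2x^2$, the dual $G$ of the Kerr--de Sitter metric $g$ is given by
\[
\rho^2G=\Delta\xi_r^2-\frac{\Xi^2}{\Delta}\big((r^2+a^2)\xi_t+a\xi_\varphi\big)^2+Y\xi_x^2+\frac{\Xi^2}{Y}\big(a(1-x^2)\xi_t+\xi_\varphi\big)^2 .
\]
Fix a smooth real function $f(r)$ equal to $-1$ near $r_e$ and to $1$ near $r_C$ and $r_c$. In the coordinates
\begin{equation}\label{star}
t_*=t-\int \frac{f\,\Xi(r^2+a^2)}{\Delta}\,dr,\qquad \varphi_*=\varphi-\int\frac{f\,\Xi a}{\Delta}\,dr,
\end{equation}
the metric extends smoothly from the exterior $\{r_e<r<r_c\}$ to $\widetilde M=\R_{t_*}\times(0,\infty)_r\times\mathbb S^2$. The hypersurfaces $r=r_e$ and $r=r_c$ are the future event and cosmological horizons. The Cauchy horizon $\CH=\{r=r_C\}$ is the boundary of $M=\{r>r_C\}$.

For $s\in\Z$ and $\mu\in\R$, let $P_{s,\mu}=|\Delta|^{-s/2}\mathcal P|\Delta|^{s/2}$, where
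\begin{equation}\label{P}
\begin{split}
\mathcal P={}&\p_r\Delta\p_r-\frac1\Delta\Big(\Xi\big((r^2+a^2)\p_t+a\p_\varphi\big)-\frac s2\Delta'\Big)^2-4s\Xi(r+iax)\p_t\\
&+\p_xY\p_x+\frac1Y\Big(\Xi\big(a(1-x^2)\p_t+\p_\varphi\big)-\frac{is}2Y'\Big)^2-\mu\rho^2 .
\end{split}
\end{equation}
Thus $P_{0,\mu}=\rho^2(\Box_g-\mu)$. For $\mu=\frac{2\Lambda}3(1+2s^2)$ one obtains the Teukolsky operator of spin $s$ in the Kinnersley frame \cite{Teu,STU}. A \emph{smooth field of spin $s$} is a function which is smooth after multiplication by $\Delta^s$ near $r=r_e$ and by $e^{\pm is\varphi_*}$ near $x=\pm1$. These fields are the smooth sections of a line bundle over $\widetilde M$. On this bundle $P_{s,\mu}$ has smooth coefficients and the principal part of $\rho^2\Box_g$.

We pose data on a compact spacelike hypersurface which crosses both outer horizons:
\[
\Sigma=\{t_*=T(r),\ r_1\le r\le r_2\},\qquad r_C<r_1<r_e,\quad r_2>r_c .
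\]
Smooth Cauchy data on $\Sigma$ form a Fr\'echet space, and they determine a solution on the future domain of dependence $D^+(\Sigma)\subset M$. A property is \emph{generic} if it holds on a dense $G_\delta$ set of data. Let $\CH_\Sigma$ be the set of points of $\CH$ with a neighborhood $U$ such that $U\cap M\subset D^+(\Sigma)$. Lemma \ref{lem:causal} shows that $\Sigma$ exists and that $\CH_\Sigma$ contains the part of $\CH$ adjacent to timelike infinity. We say that $\psi$ \emph{is $H^\sigma$ at} $p\in\CH_\Sigma$ if, for some neighborhood $U$ of $p$, the field $\psi|_{U\cap M}$ is the restriction of an element of $H^\sigma_{\mathrm{loc}}(U)$.

Let $w$ be the maximum of $(a+\sqrt{\Delta})/r^2$ on $[r_e,r_c]$. It is attained at a single point $r_0$, the radius of the corotating equatorial photon orbit (Lemma \ref{lem:orbit}). The expansion rate of this orbit and the surface gravity of $\CH$ are
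\begin{equation}\label{rates}
\nu=\frac{\sqrt{3\mm\Delta(r_0)/r_0}}{\Xi\big(r_0^2+a^2+a\sqrt{\Delta(r_0)}\big)},\qquad
\kappa_C=\frac{|\Delta'(r_C)|}{2\Xi(r_C^2+a^2)} .
\end{equation}

\begin{thm}\label{thm:main}
For all subextremal parameters,
\[
\sigma_*:=\frac12+\frac{\nu}{2\kappa_C}<1 .
\]
Let $s\in\Z$ and $\mu\in\R$. For generic smooth data on $\Sigma$, the solution of $P_{s,\mu}\psi=0$ is not $H^{\sigma-s}$ at any point of $\CH_\Sigma$, for any $\sigma>\sigma_*$. In particular, the generic smooth solution of $\Box_g\psi=\mu\psi$ is not $H^1$ at any point of $\CH_\Sigma$.
\end{thm}

\begin{thm}\label{thm:grav}
For all subextremal parameters, and for generic smooth solutions of the linearized constraint equations on $\Sigma$, the resulting solution $\dot g$ of the linearization of $\operatorname{Ric}(g)=\Lambda g$ has the following property. For every smooth vector field $V$ on $D^+(\Sigma)$ and every $\sigma>\sigma_*$, the tensor $\dot g+\mathcal L_Vg$ is not $H^\sigma$ at any point of $\CH_\Sigma$. This includes $\sigma=1$.
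\end{thm}

Both theorems rest on a family of exact solutions.

\begin{thm}\label{thm:modes}
Let $s\in\Z$ and $\mu\in\R$. For every sufficiently large integer $k$, the equation $P_{s,\mu}\psi=0$ has a nonzero smooth solution on $M$ of the form $\psi_k=e^{-i\omega_kt_*+ik\varphi_*}S(x)R(r)$, with
\[
\omega_k=\frac{kw}{1+aw}+\frac{1-i}{2}\,\nu+o(1),\qquad k\to\infty .
\]
The function $S$ is analytic on $(-1,1)$. Near $r_C$,
\begin{equation}\label{sing}
R=f_1(r)+(r-r_C)^{\zeta}f_2(r),\qquad \zeta\notin\R,\quad \Re\zeta=-s-\frac{\Im\omega_k}{\kappa_C},
\end{equation}
where $f_1,f_2$ are analytic at $r_C$ and $f_2(r_C)\ne0$.
\end{thm}

\begin{rmk}
We assume neither smallness of $a$ or $\Lambda$ nor mode stability, and no parameter values are excluded. All results are linear; we make no claim about the nonlinear Einstein equations.
\end{rmk}

\begin{rmk}
The exceptional data lie in a countable union of proper linear subspaces. Hence there is a direction in the space of data such that every line in this direction contains at most countably many exceptional points. If $\Sigma$ is part of a larger Cauchy hypersurface, Theorem \ref{thm:main} holds for generic data there as well, since restriction to $\Sigma$ is an open map.
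\end{rmk}

\subsection{Previous works}
For $\Lambda=0$, waves decay polynomially and the blue shift dominates. We mention \cite{LO,LS,Sbi} for linear instability of Cauchy horizons, and \cite{DL,Gur} for the nonlinear problem near Kerr.

For $\Lambda>0$, Hintz and Vasy \cite{HV} proved that smooth waves on slowly rotating Kerr--de Sitter spacetimes have the regularity expected from their decay rate. This bounds the regularity from below. In the opposite direction, Dafermos and Shlapentokh-Rothman \cite{DSR} proved generic $H^1$ blow-up in the subextremal range for \emph{rough} data, of regularity slightly above $H^1\times L^2$. To our knowledge, blow-up for smooth data in the full range had not been proved.

The closest work is \cite{DERS}, and the choice of the corotating equatorial modes is due to its authors. A proof along their lines needs three facts: the modes exist, $\nu<\kappa_C$ for all parameters, and the singular term in \eqref{sing} is present. In \cite{DERS} the first two are supported by asymptotic and numerical computations, and the third is the expected behavior. We prove all three. The third is not visible in the WKB expansion, whose continuation through the interior is the branch that is smooth at $\CH$.

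High frequency quasinormal modes of Kerr--de Sitter were constructed by Dyatlov for slow rotation \cite{Dy12}, and under a pinching condition on the expansion rates which excludes the most rapid rotation \cite{Dy15}. Normal hyperbolicity in the full subextremal range is due to Petersen and Vasy \cite{PV}.

Several of our devices have earlier sources. Factoring out the phase of the unstable manifold underlies the formal expansions of Dolan and Ottewill \cite{DO,Dol}. A related commutation is used for decay estimates by Mavrogiannis \cite{Mav}. High regularity at the horizons selects quasinormal modes in \cite{Vas,War}. Monodromy of the radial equation is used in \cite{MN,CLMR}.

\subsection{Structure of this paper}
Section \ref{sec:model} states an existence theorem for a model operator whose unstable manifold is the zero section. Section \ref{sec:comm} proves it. Section \ref{sec:app} reduces the Kerr--de Sitter problem to the model, proves $\nu<\kappa_C$, follows the modes to the Cauchy horizon, and deduces the main theorems.

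\section{Statement of the model theorem}\label{sec:model}

\subsection{Assumptions}
Let $I=[r_e,r_c]$, and let $D\subset\C$ be a closed disc centered at $z_0$. For $h$ in a set of positive numbers accumulating at $0$, consider
\begin{equation}\label{L}
L_h(z)=-ih\,\p_r\Delta(r)\p_r+2\big(q_0(r)+hq_1(r,z)\big)\p_r+c_h(r,z).
\end{equation}
In this section and the next we use only the following properties.
\begin{enumerate}
\item[(A1)] The coefficients are holomorphic in a fixed complex neighborhood of $I\times D$, and $c_h\to c_0$ uniformly there as $h\to0$. The functions $\Delta$ and $q_0$ are real on $I$.
\item[(A2)] $\Delta$ is positive in the interior of $I$ and has simple zeros at the endpoints.
\item[(A3)] $2q_0'\Delta-q_0\Delta'>0$ on $I$.
\end{enumerate}
By (A3), $q_0(r_e)<0<q_0(r_c)$ and $q_0/\sqrt\Delta$ has positive derivative. So $q_0$ has exactly one zero $r_0\in I$, and $\gamma:=q_0'(r_0)>0$. Our last assumption is:
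\begin{enumerate}
\item[(A4)] $c_0(r_0,z)=c_*(z-z_0)$ for a constant $c_*\ne0$.
\end{enumerate}

The semiclassical principal symbol of $-ihL_h$ is $\xi(\Delta\xi+2q_0)$. Its Hamilton flow has a hyperbolic fixed point at $(r_0,0)$ with unstable manifold $\{\xi=0\}$. The quantized defining function of this manifold is therefore a multiple of $\p_r$.

\subsection{The existence theorem}

\begin{thm}\label{thm:model}
Assume \textup{(A1)--(A4)}. For all small $h$ there are $z_h\in D$ and a nonzero function $v_h$, analytic on the closed interval $I$, such that $L_h(z_h)v_h=0$ and $z_h\to z_0$ as $h\to0$.
\end{thm}

\section{Positive commutator argument}\label{sec:comm}
The proof of Theorem \ref{thm:model} has three steps.
\begin{enumerate}
\item In Section \ref{sec:step1} we commute $N$ times with $\p_r$. This gives an estimate which gains regularity and is uniform in $h$.
\item In Section \ref{sec:step2} we compute the solution of $L_h(z)v=1$ at the trapped point, for $z$ on a circle around $z_0$.
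\item In Section \ref{sec:step3} we see that this value cannot extend holomorphically to the inside of the circle.
\end{enumerate}

\subsection{Commuting with the defining function}\label{sec:step1}

\begin{prop}\label{prop:est}
There are an integer $N\ge3$, a compact interval $I'\subset(r_e,r_c)$ with $r_0$ in its interior, and a constant $C$ with the following property. If $h$ is small, $z\in D$, $v\in C^\infty(I)$ and $L_h(z)v$ is constant, then
\begin{equation}\label{est}
\|v\|_{H^N(I')}\le C\|v\|_{C^{N-1}(I')} .
\end{equation}
Both norms are defined with ordinary derivatives, without factors of $h$.
\end{prop}

\begin{proof}
Define a weight on the interior of $I$ by
\[
W=\Delta^N\exp\Big(-2\int_{r_0}^r\frac{\Im q_1}{\Delta}\Big),\qquad\text{so that}\quad \Delta W'=(N\Delta'-2\Im q_1)W .
\]
Fix neighborhoods of the endpoints on which $|\Delta'|$ is bounded below, and take $N$ so large that $2|\Im q_1|\le(N-2)|\Delta'|$ on them. There $W/\Delta^2$ and $W$ are nonincreasing as $r$ moves towards the endpoint. On compact subsets of the interior, $W$ is bounded above and below. Hence, uniformly in $z$,
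\begin{equation}\label{W}
W\le C\Delta^2,\qquad W(r)\le CW(r')\ \text{ for $r'$ between $r_0$ and $r$}.
\end{equation}

Put $y=\p_r^Nv$ and $\tilde q=q_0+h\Re q_1$. In the equation $\p_r^NL_hv=0$, the terms containing $y''$ and $y'$ are
\[
-ih\Big(\Delta y''+\big((N+1)\Delta'-2\Im q_1\big)y'\Big)+2\tilde qy' .
\]
So that equation reads
\[
-ihW^{-1}(\Delta Wy')'+2\tilde q\,y'+\big(2Nq_0'+c_h+O_N(h)\big)y=\sum_{j<N}O_N(1)\,\p_r^jv .
\]
Multiply by $\bar yW$, integrate over $I$ and take real parts. By \eqref{W} there are no boundary terms. The first term gives $ih\int\Delta W|y'|^2$, which is imaginary. The second gives $-\int(\tilde qW)'|y|^2$. We obtain
\[
\int_IB\,|y|^2\frac W\Delta\,dr\le C_N\sum_{j<N}\int_I|\p_r^jv|\,|y|\,W\,dr,
\]
where
\[
B=N(2q_0'\Delta-q_0\Delta')+2q_0\Im q_1+\Delta(\Re c_h-q_0')+O_N(h).
\]
By (A3) we can fix $N$ large, and then take $h$ small, so that $B\ge1$ on $I$. The Cauchy--Schwarz inequality gives
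\begin{equation}\label{top}
\int_I|\p_r^Nv|^2\frac W\Delta\,dr\le C\sum_{j<N}\int_I|\p_r^jv|^2\Delta W\,dr .
\end{equation}

For $\phi\in C^\infty(I)$, integration from $r_0$ and the second bound in \eqref{W} give
\[
|\phi(r)|^2W(r)\le C\Big(|\phi(r_0)|^2+\int_I|\phi'|^2W\,dr\Big).
\]
Apply this to $\p_r^{N-1}v,\dots,v$ in turn and use \eqref{top}:
\[
\sum_{j\le N}\int_I|\p_r^jv|^2W\,dr\le C_1\sum_{j<N}\Big(|\p_r^jv(r_0)|^2+\int_I|\p_r^jv|^2\Delta W\,dr\Big).
\]
Choose $I'$ so large that $C_1\Delta\le\frac12$ on $I\setminus I'$. The integrals over $I\setminus I'$ on the right are then absorbed by the left side, and \eqref{est} follows.
\end{proof}

\subsection{The solution at the trapped set}\label{sec:step2}
Fix $\varepsilon>0$ such that $D_\varepsilon=\{|z-z_0|\le\varepsilon\}\subset D$ and $|c_*|\varepsilon<2\gamma$.

\begin{prop}\label{prop:value}
If $z\in\p D_\varepsilon$ and $v\in C^\infty(I)$ solves $L_h(z)v=1$, then
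\[
v(r_0)=\frac1{c_*(z-z_0)}+o(1)\qquad\text{as }h\to0,
\]
uniformly in $z$ and $v$.
\end{prop}

\begin{proof}
We claim that $\|v\|_{C^{N-1}(I')}$ is uniformly bounded for small $h$. Otherwise there are $h_n\to0$, $z_n\to z\in\p D_\varepsilon$ and solutions $v_n$ whose norms tend to infinity. Divide $v_n$ by its norm. By \eqref{est} and the compactness of $H^N(I')\subset C^{N-1}(I')$, a subsequence converges in $C^{N-1}(I')$ to some $v_\infty\neq0$. Since $N\ge3$, the limit satisfies
\[
2q_0v_\infty'+c_0(r,z)v_\infty=0 .
\]
As $c_0(r_0,z)\ne0$, this gives $v_\infty(r_0)=0$, so $v_\infty=O(|r-r_0|)$. But on either side of $r_0$, a nonzero solution of this equation has modulus comparable to $|r-r_0|^{-\Re c_0(r_0,z)/(2\gamma)}$. The exponent is less than $1$ by the choice of $\varepsilon$. Hence $v_\infty=0$, a contradiction.

Evaluating $L_hv=1$ at $r_0$, where $q_0$ vanishes, now gives $c_h(r_0,z)v(r_0)=1+O(h)$. The result follows from (A1) and (A4).
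\end{proof}

\subsection{Combining the steps}\label{sec:step3}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Since $\varepsilon$ can be arbitrarily small, it suffices to find $z_h\in D_\varepsilon$ for all small $h$. Suppose instead that, for a sequence $h\to0$, the operator $L_h(z)$ has no nonzero null solution analytic on $I$ for any $z\in D_\varepsilon$.

Each endpoint $r_j$ of $I$ is a regular singular point. For $n\ge1$ the coefficient of $(r-r_j)^{n-1}$ in $L_h(r-r_j)^n$ is
\[
n\big(2q_0(r_j)+2hq_1(r_j,z)-ihn\Delta'(r_j)\big).
\]
Its real part is nonzero for small $h$. By the Frobenius method, each of the equations $L_hv=0$ and $L_hv=1$ has a unique solution which is analytic at $r_j$ and has a prescribed value there. These solutions extend to the interior of $I$ and are holomorphic in $z$.

To solve $L_hv=1$ on $I$, we match the value and derivative at $r_0$ of the solutions coming from the two endpoints. This is a $2\times2$ linear system for $(v(r_e),v(r_c))$ with holomorphic coefficients. By our supposition it is invertible on $D_\varepsilon$. Hence $v(r_0)$ is holomorphic near $D_\varepsilon$, and its integral over $\p D_\varepsilon$ vanishes. By Proposition \ref{prop:value} this integral tends to $2\pi i/c_*$, a contradiction.
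\end{proof}

\section{Application to Kerr--de Sitter spacetimes}\label{sec:app}

\subsection{The photon orbit and its unstable manifold}
Let $w$ be as in Section \ref{sec:main}, and put $K_0(r)=wr^2-a$.

\begin{lmm}\label{lem:orbit}
The maximum $w$ is attained at a unique point $r_0$, which lies in $(r_e,r_c)$, and
\begin{equation}\label{factor}
K_0^2-\Delta=\Big(w^2+\frac\Lambda3\Big)\,r(r-r_0)^2(r+2r_0).
\end{equation}
Moreover $K_0(r)>0$ for real $r$ with $|r|\ge r_e$.
\end{lmm}

\begin{proof}
The derivative of $(a+\sqrt\Delta)/r^2$ tends to $+\infty$ at $r_e$ and to $-\infty$ at $r_c$. So every maximum point $r_0$ is interior, and $w>a/r_e^2$. The latter gives the last claim. On $[r_e,r_c]$ we have $K_0\ge\sqrt\Delta$ with equality at $r_0$, so the quartic $K_0^2-\Delta$ has a double zero at $r_0$. It also vanishes at $0$ and has no cubic term. This proves \eqref{factor}, and uniqueness follows.
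\end{proof}

Changing the unit of length multiplies $\nu$, $\kappa_C$ and all frequencies by the same factor, and replaces $\mu$ by another real number. \emph{From now on we assume $r_0=1$.} Comparing coefficients in \eqref{factor} gives
\begin{equation}\label{coeff}
\mm=w^2+\frac\Lambda3,\qquad 3\mm=1-\alpha+2aw .
\end{equation}
We have $w-a=\sqrt{\Delta(1)}>0$, and so $3w^2<3\mm<1+2w^2$. Therefore
\begin{equation}\label{range}
0<a<w<1,\qquad w<\sqrt\mm .
\end{equation}
For $r\ge0$ define
\begin{equation}\label{q0}
b=\sqrt{r(r+2)},\qquad q_0=\sqrt\mm\,(r-1)\,b,\qquad\text{so that}\quad\Delta=K_0^2-q_0^2 .
\end{equation}
Then $q_0'=\sqrt\mm\,(2r^2+2r-1)/b$. With $\gamma=q_0'(1)=\sqrt{3\mm}$, formula \eqref{rates} becomes
\begin{equation}\label{nu}
\Xi\nu=\frac{\gamma(w-a)}{1+aw}.
\end{equation}
On $[r_e,r_c]$ we compute
\begin{equation}\label{A3}
2q_0'\Delta-q_0\Delta'=2K_0(q_0'K_0-q_0K_0')=\frac{2\sqrt\mm\,K_0}{b}\Big(3(w-a)r^2+a(r-1)^2\Big)>0 .
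\end{equation}
This will be assumption (A3).

The geometric meaning of $q_0$ is as follows. On $x=\xi_x=0$, with $\Xi\xi_t=-w$ and $\Xi\xi_\varphi=1+aw$, we have
\[
\rho^2G=\Delta\Big(\xi_r-\frac{q_0}\Delta\Big)\Big(\xi_r+\frac{q_0}\Delta\Big).
\]
The photon orbit is $r=1$, $\xi_r=0$. The function $\xi_r-q_0/\Delta$ defines its unstable manifold, and is the restriction of the defining function used in \cite{Jia}.

\subsection{Comparison with the surface gravity}

\begin{prop}\label{prop:ineq}
For all subextremal parameters, $\nu<\kappa_C$.
\end{prop}

\begin{proof}
The function $K_0-q_0$ is negative at $0$ and positive at $r_e$. By \eqref{q0} its zeros are roots of $\Delta$, so it vanishes at $r_C$. In this proof we write $r=r_C\in(0,1)$, $b=b(r_C)$ and $\tau=w/\sqrt\mm\in(0,1)$. From $K_0(r)=q_0(r)$ we get
\begin{align*}
-\tfrac12\Delta'(r)&=-q_0(K_0'-q_0')=\mm(1-r)\,(2\tau rb+1-2r-2r^2),\\
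w-a&=w(1-r^2)+q_0(r)=\sqrt\mm\,(1-r)\,\big(\tau(1+r)-b\big).
\end{align*}
Both left sides are positive. By \eqref{rates} and \eqref{nu},
\[
\frac\nu{\kappa_C}=\frac{r^2+a^2}{1+aw}\cdot\frac{\sqrt3\,\big(\tau(1+r)-b\big)}{2\tau rb+1-2r-2r^2}.
\]
By \eqref{range} the first factor is less than $\frac{r^2+a^2}{1+a^2}<\frac{1+r^2}2$. So it suffices to prove that
\[
E(\tau):=2(2\tau rb+1-2r-2r^2)-\sqrt3\,(1+r^2)\big(\tau(1+r)-b\big)>0 .
\]
Since $b^2=(1+r)^2-1$ and $r<1$, we have $2b\le\sqrt3(1+r)$. Together with $2r\le1+r^2$ this gives
\[
E'(\tau)=4rb-\sqrt3(1+r^2)(1+r)\le0,
\]
so $E(\tau)\ge E(1)$. Finally, $(1+r-b)(1+r+b)=1$ and $b\ge\sqrt3\,r$. Hence
\[
(1+r+b)E(1)=2(1-r+b)-\sqrt3(1+r^2)\ge(1-r)\big(2-\sqrt3(1-r)\big)>0 .\qedhere
\]
\end{proof}

\subsection{The angular equation}
For $\omega\in\C$ and $k\in\Z$, put
\[
K=\Xi\big((r^2+a^2)\omega-ak\big)-\tfrac{is}2\Delta',\qquad H=\Xi\big(k-a\omega(1-x^2)\big)-\tfrac s2Y' .
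\]
The function $e^{-i\omega t+ik\varphi}S(x)u(r)$ is annihilated by \eqref{P} if, for some $\lambda\in\C$,
\begin{align}
\mathcal AS:=-(YS')'+\Big(\frac{H^2}Y+4s\Xi a\omega x+\mu a^2x^2\Big)S&=\lambda S,\label{ang}\\
(\Delta u')'+\Big(\frac{K^2}\Delta+4is\Xi\omega r-\mu r^2-\lambda\Big)u&=0 .\label{rad}
\end{align}
For large $k$ we define $h$ and $z$ by
\begin{equation}\label{hz}
\Xi k=\frac{1+aw}h,\qquad\Xi\omega=\frac wh+z .
\end{equation}
With $K_1=z(r^2+a^2)-\frac{is}2\Delta'$, we then have
\begin{equation}\label{KH}
hK=K_0+hK_1,\qquad hH=1+awx^2-haz(1-x^2)-\tfrac{hs}2Y' .
\end{equation}

\begin{lmm}\label{lem:ang}
Let $z$ range over a bounded open set. For large $k$ there is a holomorphic function $\lambda_h(z)$ with
\begin{equation}\label{lambda}
h\lambda_h(z)=h^{-1}+\gamma-2az+o(1)
\end{equation}
uniformly in $z$, for which \eqref{ang} has a nonzero solution
\[
S=(1-x)^{(k+s)/2}(1+x)^{(k-s)/2}\tilde S(x),\qquad\tilde S\text{ analytic on }[-1,1].
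\]
In particular $e^{ik\varphi}S$ satisfies the spin $s$ smoothness condition at the poles.
\end{lmm}

\begin{proof}
Since $\Delta$ has four distinct real roots, $\Delta''=2(1-\alpha)-4\Lambda r^2$ has two. So $\alpha<1$ and $0\le1-Y\le x^2$. By \eqref{coeff},
\[
(1+awx^2)^2-Y=\gamma^2x^2+a^2\mm x^4 .
\]
Using \eqref{KH} and $Y'(0)=0$, we can therefore write
\[
h\mathcal A=h^{-1}-2az+\mathcal O+\mathcal R(z),\qquad \mathcal O=-h\p_xY\p_x+\frac{\gamma^2x^2+a^2\mm x^4}{hY}.
\]
Here $\mathcal R(z)$ is multiplication by a function which is polynomial in $z$ and satisfies
\begin{equation}\label{rem}
|\mathcal R|\le C\,\frac{|x|+h}Y\le C'h^{1/2}\Big(1+\frac{x^2}{hY}\Big).
\end{equation}
The second inequality uses $|x|\le h^{1/2}(1+x^2/h)$ and $1/Y\le1+x^2/Y$.

Take the Friedrichs extension of $\mathcal O$ on $L^2(-1,1)$, and apply Dirichlet--Neumann bracketing at $x=\pm h^{1/3}$. Outside these points the potential is at least $\gamma^2h^{-1/3}$. Between them, after the substitution $x=h^{1/2}X$, the quadratic form is $1+o(1)$ times that of $-\p_X^2+\gamma^2X^2$ on $|X|\le h^{-1/6}$. So the two lowest eigenvalues of $\mathcal O$, counted with multiplicity, tend to $\gamma$ and $3\gamma$.

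By \eqref{rem}, $(\mathcal O+1)^{-1/2}\mathcal R(\mathcal O+1)^{-1/2}$ has norm $O(h^{1/2})$. Fix a circle centered at $\gamma$ of any radius less than $\gamma$. For small $h$, a Neumann series shows that the resolvent of the form sum $\mathcal O+\mathcal R(z)$ exists on this circle, is holomorphic in $z$, and differs from that of $\mathcal O$ by $O(h^{1/2})$. Its Riesz projector thus has rank one. The enclosed eigenvalue is holomorphic in $z$ and equals $\gamma+o(1)$, which proves \eqref{lambda}.

The points $x=1$ and $x=-1$ are regular singular for \eqref{ang}, with exponents $\pm\frac{k+s}2$ and $\pm\frac{k-s}2$ respectively. The eigenfunction is in $L^2$, so for $k>|s|$ it belongs to the positive exponent at both.
\end{proof}

\subsection{The conjugated radial operator}
From now on $\lambda=\lambda_h(z)$. Each root $r_j$ of $\Delta$ is a regular singular point of \eqref{rad}, with exponents $\pm\theta_j$, where
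\begin{equation}\label{theta}
\theta_j=\frac{iK(r_j)}{\Delta'(r_j)}=\frac s2+\frac{i\,\Xi\big((r_j^2+a^2)\omega-ak\big)}{\Delta'(r_j)} .
\end{equation}

\begin{prop}\label{prop:qnm}
For large $k$ there is $z=\frac{1-i}2\Xi\nu+o(1)$ for which \eqref{rad} has a nonzero solution $u$ on $(r_e,r_c)$ such that $(r-r_e)^{\theta_e}u$ is analytic at $r_e$ and $(r_c-r)^{-\theta_c}u$ is analytic at $r_c$.
\end{prop}

\begin{proof}
Let $\vartheta=q_0/K_0$. By Lemma \ref{lem:orbit} and \eqref{q0}, $\vartheta$ is analytic on $I=[r_e,r_c]$ and
\[
\vartheta(r_e)=-1,\qquad\vartheta(r_c)=1,\qquad1-\vartheta^2=\Delta/K_0^2 .
\]
We move the unstable manifold $\xi_r=q_0/\Delta$ to the zero section by writing
\[
u=\exp\Big(i\int_1^r\frac{\vartheta K}\Delta\,dr\Big)\,v .
\]
The two conditions on $u$ hold exactly when $v$ is analytic at both endpoints. Equation \eqref{rad} becomes
\[
(\Delta v')'+2i\vartheta Kv'+\Big(i(\vartheta K)'+\frac{K^2}{K_0^2}+4is\Xi\omega r-\mu r^2-\lambda\Big)v=0 .
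\]
Multiply this by $-ih$. Since $h\vartheta K=q_0+h\vartheta K_1$, the result has the form \eqref{L} with $q_1=\vartheta K_1$. By \eqref{KH} and \eqref{lambda}, the terms of order $h^{-1}$ in $c_h$ cancel, and $c_h$ converges to
\[
c_0=q_0'-i\Big(\frac{2K_1}{K_0}+4iswr-\gamma+2az\Big).
\]
The convergence is uniform for $r$ in a complex neighborhood of $I$ and bounded $z$. Thus (A1) and (A2) hold, and (A3) is \eqref{A3}.

At $r=1$ we have $\Delta'=2K_0K_0'=4wK_0$, so the terms containing $s$ cancel. By \eqref{nu},
\[
c_0(1,z)=(1+i)\gamma-2iz\,\frac{1+aw}{w-a}=-\frac{2i\gamma}{\Xi\nu}\Big(z-\frac{1-i}2\,\Xi\nu\Big).
\]
This is (A4), and Theorem \ref{thm:model} applies.
\end{proof}

\subsection{Continuation to the Cauchy horizon}
Let $z$ and $u$ be given by Proposition \ref{prop:qnm}. By \eqref{KH} and \eqref{theta},
\begin{equation}\label{beta}
\Im\theta_j=\frac{\beta_j}h+O(1),\qquad\beta_j=\frac{K_0(r_j)}{\Delta'(r_j)} .
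\end{equation}
Both $K_0$ and $\Delta'$ are positive at $r_-$ and at $r_e$, so
\begin{equation}\label{signs}
\beta_->0,\qquad\beta_e>0 .
\end{equation}
Also $\beta_C\ne0$ by \eqref{factor}, so $\theta_C\notin\R$ for large $k$. Hence \eqref{rad} has a basis of solutions near $r_C$ of the form
\[
u_\pm=(r-r_C)^{\pm\theta_C}F_\pm(r),\qquad F_\pm\text{ analytic},\quad F_\pm(r_C)=1 .
\]
Continue $u$ through the upper half plane to $(r_C,r_e)$, and write $u=d_+u_++d_-u_-$ there.

\begin{prop}\label{prop:nonzero}
For all large $k$, $d_-\neq0$.
\end{prop}

\begin{proof}
Suppose that $d_-=0$. We show that $u$ would then grow faster along a certain loop than the equation allows. The function
\[
(r-r_C)^{-\theta_C}(r-r_e)^{\theta_e}(r-r_c)^{-\theta_c}\,u(r),\qquad\Im r>0,
\]
extends holomorphically across every point of $(r_-,\infty)$. It solves a linear equation with no singular point off the real axis, so it is holomorphic on $\C\setminus(-\infty,r_-]$. Therefore continuation along a loop in this slit plane which winds once counterclockwise around $r_C,r_e,r_c$ multiplies $u$ by
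\[
\mathcal M=e^{2\pi i(\theta_C-\theta_e+\theta_c)} .
\]
The residues of $((r^2+a^2)\omega-ak)/\Delta$ sum to zero, because this function is $O(r^{-2})$ at infinity. So $\theta_-+\theta_C+\theta_e+\theta_c=2s$, and \eqref{beta} gives
\begin{equation}\label{lower}
\log|\mathcal M|=2\pi\Im(\theta_-+2\theta_e)=\frac{2\pi(\beta_-+2\beta_e)}h+O(1).
\end{equation}

We now bound $\mathcal M$ from above. Deform the loop to the keyhole contour $\Gamma$ formed by the circles $|r|=\delta^{-1}$ and $|r-r_-|=\delta$ and the two sides of the segment $[-\delta^{-1},r_--\delta]$. Put $Q_0=K_0^2-\Delta$. It is positive on $(-\infty,r_-]$, so for small $\delta$ it has no zero on $\Gamma$. Let $\eta$ be a branch of $\sqrt{Q_0}$, continuous along the parametrized path $\Gamma$. On the segments $\eta\,dr/\Delta$ is real. On the large circle $|\eta/\Delta|=O(\delta^2)$. On the small circle $|\eta/\Delta|=\beta_-/\delta+O(1)$. By \eqref{signs} we can thus fix $\delta$, independently of $h$, so that
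\[
J:=\int_\Gamma\Big|\Im\frac{\eta\,dr}\Delta\Big|\le2\pi(\beta_-+\beta_e).
\]

By \eqref{KH} and \eqref{lambda}, equation \eqref{rad} on $\Gamma$ has the form
\[
h^2\Delta(\Delta u')'+\big(Q_0+O(h)\big)u=0 .
\]
The functions $y_\pm=h\Delta u'\pm i\eta u$ therefore satisfy
\[
y_\pm'=\pm\frac{i\eta}{h\Delta}\,y_\pm+O(|y_+|+|y_-|).
\]
By Gronwall's inequality, $(|y_+|^2+|y_-|^2)^{1/2}$ grows along $\Gamma$ by a factor of at most $Ce^{J/h}$. This quantity equals $\sqrt2\,(|h\Delta u'|^2+|Q_0||u|^2)^{1/2}$. It is nonzero, and it is multiplied by exactly $|\mathcal M|$. Hence
\[
\log|\mathcal M|\le\frac{2\pi(\beta_-+\beta_e)}h+O(1).
\]
Since $\beta_e>0$, this contradicts \eqref{lower} for small $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modes}]
In the exterior, set $\psi_k=e^{-i\omega t+ik\varphi}S\,\Delta^{-s/2}u$. The asymptotics of $\omega=\omega_k$ follow from \eqref{hz} and Proposition \ref{prop:qnm}. In the coordinates \eqref{star}, the radial factor of $\psi_k$ is
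\begin{equation}\label{Ru}
R=|\Delta|^{-s/2}\exp\Big(-i\int\frac{f\,\Xi((r^2+a^2)\omega-ak)}\Delta\,dr\Big)\,u .
\end{equation}
By \eqref{theta}, on each side of a horizon and up to a nonvanishing analytic factor, $\Delta^sR$ equals $|r-r_e|^{\theta_e}u$ near $r_e$, and $R$ equals $|r-r_j|^{-\theta_j}u$ near $r_j\in\{r_C,r_c\}$. By Proposition \ref{prop:qnm}, $\Delta^sR$ extends analytically across $r_e$ and $R$ extends analytically across $r_c$. The radial equation has no other singular point in $(r_C,\infty)$. So $\psi_k$ extends to a smooth solution of spin $s$ on $M$.

On $(r_C,r_e)$, this extension corresponds under \eqref{Ru} to a nonzero solution of \eqref{rad} with exponent $-\theta_e$ at $r_e$. As $\theta_e\notin\R$, such a solution is unique up to a constant, so it is a nonzero multiple of $d_+u_++d_-u_-$. This gives \eqref{sing} with $\zeta=-2\theta_C$, and $f_2(r_C)\ne0$ by Proposition \ref{prop:nonzero}. The value of $\Re\zeta$ follows from \eqref{theta}, \eqref{rates} and $\Delta'(r_C)<0$.
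\end{proof}

\subsection{Generic solutions}
We first record the causal facts used in Section \ref{sec:main}. The time orientation is the one for which $t$ increases to the future in the exterior. Then $r$ decreases to the future on $r_C<r<r_e$ and increases to the future on $r>r_c$.

\begin{lmm}\label{lem:causal}
There is a smooth $T$ such that $t_*-T(r)$ has timelike differential and increases to the future on $r_1\le r\le r_2$. For any such $T$ there is $t_0$ with $\CH\cap\{t_*>t_0\}\subset\CH_\Sigma$.
\end{lmm}

\begin{proof}
For a constant $C$,
\begin{equation}\label{cone}
\rho^2G(dt_*+C\,dr)=\rho^2G(dt_*)-2Cf\,\Xi(r^2+a^2)+C^2\Delta .
\end{equation}
In the exterior $dt$ is timelike, because $a^2\Delta<(r^2+a^2)^2$. By \eqref{cone} we may take $T'$ large and positive near $[r_1,r_e]$, and large and negative near $[r_c,r_2]$. Time cones are convex, so a partition of unity produces $T'$.

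For large $C>0$, \eqref{cone} is negative on $[r_C,r_1]$. So on $r_C<r\le r_1$, the function $t_*+Cr$ increases along past directed causal curves, as $r$ does. A past inextendible causal curve starting there reaches $r=r_1$, since its speed with respect to $r$ is bounded on compact subintervals of $(r_C,r_e)$. If it starts at $t_*>t_0:=T(r_1)+C(r_1-r_C)$, it arrives with $t_*>T(r_1)$. Afterwards it stays in $r_1\le r\le r_2$. There $t_*-T(r)$ has compact level sets and decreases along the curve, so the curve meets $\Sigma$.
\end{proof}

Fix a countable family of coordinate boxes $U$ which avoid the poles, meet $\CH$ and satisfy $U\cap M\subset D^+(\Sigma)\cap\{r<r_1\}$. We choose it so that every neighborhood of a point of $\CH_\Sigma$ contains the closure of one of them. If $\psi$ is $H^\sigma$ at some point of $\CH_\Sigma$, then for one of these boxes and some integer $n$,
\begin{equation}\label{dual}
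\Big|\int\psi\,\phi\Big|\le n\,\|\phi\|_{H^{-\sigma}(\R^4)}\qquad\text{for all }\phi\in C_c^\infty(U\cap M).
\end{equation}

\begin{lmm}\label{lem:sob}
Suppose that near $\CH$ in $U\cap M$,
\[
\psi=F(t_*,x,\varphi_*)\big(f_1(r)+(r-r_C)^\zeta f_2(r)\big),
\]
where $F\not\equiv0$ is smooth, $f_1,f_2$ are smooth at $r_C$, $f_2(r_C)\ne0$ and $\zeta\notin\R$. Then \eqref{dual} fails for every $n$ and every $\sigma>\Re\zeta+\frac12$.
\end{lmm}

\begin{proof}
Fix a positive integer $\ell>\max(\sigma,\Re\zeta)$. Since $y^\zeta$ is not a polynomial, there is $\chi\in C_c^\infty((1,2))$ with $\int\chi y^j\,dy=0$ for $0\le j<\ell$ and $\int\chi y^\zeta\,dy\neq0$. Choose a test function $\phi_0(t_*,x,\varphi_*)$ with $\int F\phi_0\ne0$, and set $\phi_\epsilon=\epsilon^{-1}\chi((r-r_C)/\epsilon)\,\phi_0$.

By Taylor's theorem $|\int\psi\phi_\epsilon|\ge c\,\epsilon^{\Re\zeta}$ for small $\epsilon$, with $c>0$. Since $\hat\chi$ vanishes to order $\ell$ at $0$, Plancherel's theorem gives $\|\phi_\epsilon\|_{H^{-\sigma}}\le C\epsilon^{\sigma-1/2}$. Let $\epsilon\to0$.
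\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality $\sigma_*<1$ is Proposition \ref{prop:ineq}. For a box $U$, a rational $\sigma>\sigma_*-s$ and a positive integer $n$, let $X_{U,\sigma,n}$ be the set of data whose solution satisfies \eqref{dual}. This set is convex and symmetric. It is closed, because on compact subsets of $D^+(\Sigma)$ the solution depends continuously on the data.

If it had an interior point, it would contain a neighborhood of $0$. Every solution would then satisfy \eqref{dual} with some constant. But for the solutions of Theorem \ref{thm:modes},
\[
\Re\zeta+\tfrac12\to\sigma_*-s\qquad\text{as }k\to\infty,
\]
and their data on $\Sigma$ are smooth. For large $k$ this contradicts Lemma \ref{lem:sob}. So each $X_{U,\sigma,n}$ is nowhere dense. By Baire's theorem the complement of their union is a dense $G_\delta$, and its elements have the stated property.
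\end{proof}

\subsection{The linearized Einstein equations}
Let $(l,n,m,\bar m)$ be the Kinnersley frame. Away from the poles it is smooth across $\CH$, and near $\CH$ we have $l=\p_r$ in the coordinates \eqref{star}. For a symmetric $2$-tensor $\dot g$ with linearized Weyl tensor $\dot C$, put $\Psi[\dot g]=\dot C(l,m,l,m)$. We use three standard facts.
\begin{enumerate}
\item[(F1)] A smooth solution of the linearized constraints on $\Sigma$ is induced by a smooth solution $\dot g$ on $D^+(\Sigma)$, which is unique up to a term $\mathcal L_Vg$. In linearized harmonic gauge it can be chosen to depend linearly and continuously on the data; see \cite{FH}.
\item[(F2)] The second order operator $\Psi$ is gauge invariant: $\Psi[\mathcal L_Vg]=0$ for all $V$. This holds because $g$ is of Petrov type D and $l$ is a principal null direction \cite{Teu}.
\item[(F3)] There is a second order differential operator $\mathcal S$ with smooth coefficients, from fields of spin $-2$ to complex symmetric $2$-tensors, with the following property. If $\Phi$ solves the Teukolsky equation of spin $-2$, then $\dot g=\Re\mathcal S\Phi$ solves the linearized Einstein equations, and $\Psi[\dot g]$ is a nonzero constant multiple of $l^4\overline\Phi$. This is the Hertz potential construction of \cite{KC,Wal}; see \cite{DS,DERS} for nonzero cosmological constant.
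\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:grav}]
If $\dot g+\mathcal L_Vg$ is $H^\sigma$ at a point of $\CH_\Sigma$, then by (F2) $\Psi[\dot g]$ satisfies \eqref{dual} with $\sigma-2$ in place of $\sigma$, for some $U$ and $n$. By (F1), the data for which this bound holds form a closed, convex, symmetric set. As in the previous proof, it suffices to find, for each $U$ and each rational $\sigma>\sigma_*$, one smooth solution which violates the bound for all $n$.

Let $\Phi=\psi_k$ be given by Theorem \ref{thm:modes} with $s=-2$ and $\mu=6\Lambda$. By (F3), $\dot g=\Re\mathcal S\Phi$ is a smooth real solution on $M$. Near $\CH$, the field $\Psi[\dot g]$ is a nonzero multiple of $\p_r^4\overline\Phi$. Since $\zeta\notin\R$, it has the form in Lemma \ref{lem:sob} with exponent $\bar\zeta-4$. As $k\to\infty$,
\[
\Re(\bar\zeta-4)+\tfrac12\to\sigma_*-2<\sigma-2 .
\]
Lemma \ref{lem:sob} applies for large $k$ and completes the proof.
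\end{proof}

\end{document}
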